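\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\II}{\mathrm{II}}
\newcommand{\calL}{\mathcal L}
\newcommand{\calT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A Cohn-Vossen inequality in dimension three]{A sharp Cohn-Vossen inequality for three-manifolds of nonnegative curvature}
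\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete noncompact three-manifold of nonnegative sectional curvature satisfies $\int\sqrt{K_1K_2K_3}\le\pi^2$, where $K_1,K_2,K_3$ are the principal sectional curvatures. For positive curvature, equality holds exactly when the manifold is a convex hypersurface of $\R^4$ whose Gauss image is a hemisphere. We also bound the corresponding integral over a unit ball by an absolute constant when the sectional curvature is at least $-1$. No lower volume bound is assumed. The proofs test the Einstein tensor against solutions of a Monge--Amp\`ere equation of Darboux type.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper deals with scale invariant integral bounds for the curvature of three-manifolds. Let $(M,g)$ be a smooth, connected, complete Riemannian three-manifold without boundary. We write its Einstein tensor as
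\[
G=\tfrac12\scal\, g-\Ric .
\]
For a unit vector $\nu$, the number $G(\nu,\nu)$ is the sectional curvature of the plane $\nu^\perp$. The eigenvalues $K_1,K_2,K_3$ of $G$ are the principal sectional curvatures. Thus $\sec\ge0$ means that $G$ is positive semidefinite, and the second Bianchi identity says that $\Div G=0$.

Cohn-Vossen \cite{CV} proved that a complete noncompact surface of nonnegative curvature has total curvature at most $2\pi$. For a convex surface in $\R^3$ this is elementary, because its Gauss image lies in a hemisphere. The content of the theorem is that no embedding is needed. Poor \cite{Po} and Walter \cite{Wa} obtained the analogous inequality in dimension four, where the Gauss--Bonnet--Chern integrand is nonnegative if $\sec\ge0$.

In odd dimensions there is no Gauss--Bonnet--Chern integrand. Nevertheless, the Jacobian of the Gauss map of a convex hypersurface is still intrinsic. If $M\subset\R^4$ has second fundamental form $S\ge0$, then the Gauss equation reads $G=\cof S$, so that $\det S=\sqrt{\det G}$. A noncompact convex hypersurface therefore satisfies
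\begin{equation}\label{question}
\int_M\sqrt{K_1K_2K_3}\le\tfrac12|\mathbb S^3|=\pi^2 .
\end{equation}
The three-dimensional case of the problem of extending Cohn-Vossen's theorem is then to decide whether \eqref{question} holds without an embedding. This case cannot be reduced to the embedded one, since a generic three-dimensional metric has no isometric embedding in $\R^4$, even locally.

Earlier work in dimension three has mostly followed a different formulation, due to Yau \cite[Problem 9]{Ya}. It concerns the growth on large balls of the integrals of the elementary symmetric functions of $\Ric$. Petrunin \cite{Pet} bounded the integral of the scalar curvature under a lower sectional curvature bound. See \cite{Zh} for three-manifolds with $\Ric\ge0$, and \cite{Yang} for counterexamples involving higher symmetric functions. Petrunin's theorem gives $\int_{B_R}\scal\le CR$ when $\sec\geq 0$. This estimate is of degree one in the curvature, whereas \eqref{question} has the critical degree $3/2$. For negatively curved metrics, the integral of $\sqrt{|\det G|}$ was introduced by Chow and Hamilton \cite{CH} as a monotone quantity for the cross curvature flow. We have not seen \eqref{question} stated as a conjecture, and we know of no earlier proof that its left hand side is always finite.

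\subsection{The main results}
Our first theorem shows that \eqref{question} is intrinsic, and that equality in it produces the embedding. We denote by
$\theta=\lim_{R\to\infty}\vol B_R(p)/(\frac43\pi R^3)\in[0,1]$ the asymptotic volume ratio.

\begin{theorem}[Cohn-Vossen inequality in dimension three]\label{thm:global}
Let $(M,g)$ be a complete noncompact three-manifold with $\sec\ge0$. Then
\[
\int_M\sqrt{K_1K_2K_3}\le\pi^2(1-\theta)\le\pi^2 .
\]
If $\sec>0$, then the integral equals $\pi^2$ if and only if $M$ is isometric to a complete convex hypersurface of $\R^4$ whose Gauss image is an open hemisphere.
\end{theorem}

The paraboloid $x_4=|x|^2/2$ attains equality. It also shows that the choice of integrand matters. For large $\rho=|x|$, its Ricci eigenvalues are comparable to $\rho^{-4},\rho^{-2},\rho^{-2}$, and its volume element is comparable to $\rho^3d\rho$. Hence $\int\sqrt{\det\Ric}$ and $\int\scal^{3/2}$ are both infinite.

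The second theorem is a counterpart of Petrunin's estimate at the critical degree.

\begin{theorem}[Local bound]\label{thm:local}
There is an absolute constant $C$ such that every complete three-manifold with $\sec\ge-1$ satisfies
\[
\int_{B_1(p)}\sqrt{(K_1+1)(K_2+1)(K_3+1)}\le C\qquad\text{for all }p\in M .
\]
\end{theorem}

The constant does not depend on the volume of the ball, so the bound persists under collapse.

\begin{corollary}\label{cor:closed}
Every closed three-manifold with $\sec\ge0$ satisfies $\int_M\sqrt{K_1K_2K_3}\le C$, with $C$ absolute. If $M$ is a three-sphere containing an embedded totally geodesic two-sphere, then the integral is at most $2\pi^2$.
\end{corollary}

We expect the bound $2\pi^2$ for all closed manifolds of nonnegative curvature, but we do not prove it. Our method also gives nothing under a lower bound on the Ricci curvature alone.

The starting point is Serre's compensated integrability \cite{Se}. To bound $\int(\det T)^{1/(n-1)}$ for a divergence-free field $T$ of positive matrices on $\R^n$, Serre pairs $T$ with the Hessian of a solution of a Monge--Amp\`ere equation and applies the arithmetic-geometric mean inequality. On manifolds, arguments of this kind lead to constants that degenerate as $\theta\to0$; compare \cite{Br}. The extremal manifolds of Theorem~\ref{thm:global} have $\theta=0$.

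We therefore use a different equation. The height function $v$ of a convex graph in $\R^4$ satisfies $\nabla^2v=\sqrt{1-|\nabla v|^2}\,S$, and so
\begin{equation}\label{darboux}
\det\nabla^2v=(1-|\nabla v|^2)^{3/2}\sqrt{\det G}.
\end{equation}
This is the three-dimensional form of the Darboux equation of surface theory \cite{HH}, and it makes sense on any manifold with $\sec\ge0$. We show that a small perturbation of \eqref{darboux} can be solved on almost convex domains, however large the right hand side is. A divergence identity then bounds $\int\sqrt{\det G}$ by a boundary integral, to which the two-dimensional Gauss--Bonnet theorem applies.

\subsection{Key estimates}
We identify symmetric $2$-tensors with endomorphisms and write $T:B=\tr(TB)$. A {\it domain} is a compact three-dimensional submanifold $D\subsetneq M$ with smooth boundary. Its outer unit normal is $\nu$, and the second fundamental form $\II$ of $\p D$ is positive for Euclidean balls. We set $d=\dist(\cdot,\p D)$ on $D$ and $r_D=\max_Dd$.

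Fix a constant $\kappa\ge0$. For a smooth function $v$ with $|\nabla v|<1$, define
\begin{equation}\label{notation}
X=\nabla v,\qquad w=\sqrt{1-|X|^2},\qquad
B=\frac{\nabla^2v+\kappa(g-dv\otimes dv)}{w},\qquad T=G+\kappa^2g .
\end{equation}
We call $v$ {\it admissible} if $|\nabla v|<1$ and $B>0$. If $M$ is a hypersurface in the hyperbolic space of curvature $-\kappa^2$ and $-v$ is a Busemann function, then $B$ is the second fundamental form up to sign. We will not use this fact. Finally, for $w=\cos\vartheta$ with $0\le\vartheta\le\pi/2$, let
\begin{equation}\label{ab}
a(w)=\frac{\vartheta}{\sin\vartheta}=\int_0^\infty\frac{dt}{w+\cosh t},\qquad b(w)=w\,a'(w).
\end{equation}
The integral formula shows that $a$ is smooth on $[0,1]$, with $a'<0<a''$. In particular $b\le0$.

The first ingredient is pointwise.

\begin{proposition}[Divergence inequality]\label{prop:div}
Assume $\sec\ge-\kappa^2$ and let $v$ be admissible. Then
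\[
\Div\Big(e^{-\kappa v}\big[a(w)\,TX+b(w)(\cof B)X\big]\Big)\ge e^{-\kappa v}\Big(T:B-\det B-\frac\pi2\kappa\tr T\Big).
\]
\end{proposition}

For $\kappa=0$ equality holds. The right hand side then has the form of Chern's boundary integrand \cite{Ch} for a four-manifold, with $B$ in place of the second fundamental form.

The second ingredient is an existence theorem without any smallness condition on the data.

\begin{theorem}[Dirichlet problem]\label{thm:dirichlet}
Let $\kappa>0$, and let $D$ be a domain with $\sec\ge-\kappa^2$ on $D$ and $\II>-\kappa g$ on $\p D$. For every $f\in C^\infty(D)$ with $f>\kappa^3$, there is an admissible $v\in C^\infty(D)$ such that
\[
\det B=f\ \text{ in }D,\qquad v=0\ \text{ on }\p D,\qquad -d\le v\le0 .
\]
\end{theorem}

Together they give the estimate from which all our results follow.

\begin{theorem}[Estimate on domains]\label{thm:domain}
Let $\kappa>0$, and let $D$ be a domain with $\sec>-\kappa^2$ on $D$ and $\II>-\kappa g$ on $\p D$. Put $k=\sqrt{\det T}$, and let $v$ be given by Theorem~\ref{thm:dirichlet} with $f=k+\kappa^3$. Then $T:B\ge3k$ and
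\begin{equation}\label{key}
2\int_Dk+\int_D(T:B-3k)\le\frac\pi2\int_{\p D}T(\nu,\nu)+\kappa e^{\kappa r_D}\int_D\Big(\frac\pi2\tr T+\kappa^2\Big).
\end{equation}
\end{theorem}

Proposition~\ref{prop:div} is proved in Section~\ref{sec:div}. Section~\ref{sec:pde} contains the a priori estimates and the proofs of Theorems~\ref{thm:dirichlet} and~\ref{thm:domain}. In Section~\ref{sec:main} we construct suitable domains and deduce Theorems~\ref{thm:global} and~\ref{thm:local} and Corollary~\ref{cor:closed}.

\section{Codazzi defect and the divergence inequality}\label{sec:div}

The computations of this section are local. We fix a local orientation and an oriented orthonormal frame $e_1,e_2,e_3$, and we sum over repeated indices. In dimension three the curvature tensor is given by
\begin{equation}\label{curv}
\langle R(\xi_1,\xi_2)\xi_3,\xi_4\rangle=G(\xi_1\times\xi_2,\ \xi_4\times\xi_3).
\end{equation}
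With the notation \eqref{notation}, put
\[
s=|X|^2=1-w^2,\qquad \Phi=\cof B,\qquad E=T-\Phi .
\]
Then
\begin{equation}\label{cof}
\Phi(\xi_1\times\xi_2,\ \xi_4\times\xi_3)=B(\xi_1,\xi_4)B(\xi_2,\xi_3)-B(\xi_1,\xi_3)B(\xi_2,\xi_4),
\end{equation}
and the definitions of $B$ and $w$ give
\begin{equation}\label{first}
\nabla X=wB-\kappa(g-X\otimes X),\qquad \nabla w=-BX+\kappa wX .
\end{equation}
The tensor $E$ measures the failure of the Gauss equation for $B$. The next lemma says that it also controls the failure of the Codazzi equation.

\begin{lemma}\label{lem:codazzi}
Let $\kappa\ge0$ and let $v$ be smooth with $|\nabla v|<1$. Then
\begin{align}
w(\nabla_lB_{ij}-\nabla_jB_{il})&=E(e_l\times e_j,\ e_i\times X),\label{codazzi}\\
w\langle\Div\Phi,X\rangle&=T(BX,X)-s\,T:B+2s\det B.\label{divcof}
\end{align}
\end{lemma}

\begin{proof}
We differentiate $wB_{ij}=\nabla_jX_i+\kappa(g_{ij}-X_iX_j)$ and use the Ricci identity, \eqref{curv} and \eqref{first}:
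\begin{align*}
\nabla_l(wB_{ij})-\nabla_j(wB_{il})
&=G(e_l\times e_j,\,e_i\times X)-\kappa(X_j\nabla_lX_i-X_l\nabla_jX_i)\\
&=T(e_l\times e_j,\,e_i\times X)-\kappa w(B_{il}X_j-B_{ij}X_l).
\end{align*}
On the other hand, \eqref{first} and \eqref{cof} give
\[
w_lB_{ij}-w_jB_{il}=\Phi(e_l\times e_j,\,e_i\times X)-\kappa w(B_{il}X_j-B_{ij}X_l).
\]
Subtracting, we obtain \eqref{codazzi}.

By \eqref{codazzi}, we have $w\,\epsilon_{lqm}\nabla_lB_{iq}=E(e_m,e_i\times X)$. Since $\Phi_{pl}=\frac12\epsilon_{pij}\epsilon_{lqm}B_{iq}B_{jm}$, it follows that
\[
wX_p\nabla_l\Phi_{pl}=\epsilon_{pij}X_p\,E(Be_j,\,e_i\times X)=E\big(Be_j,\,(e_j\times X)\times X\big).
\]
Now $(e_j\times X)\times X=X_jX-se_j$, so the last expression equals $E(BX,X)-s\,E:B$. This is \eqref{divcof}, because $\Phi B=(\det B)g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:div}]
Write $\tau=T:B$, $\delta=\det B$ and $\sigma=T(BX,X)$. From $\Div T=0$, \eqref{first} and \eqref{divcof}, we get
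\begin{align*}
e^{\kappa v}\Div(e^{-\kappa v}a\,TX)&=aw\tau-a'\sigma-\kappa\big[a\tr T-wa'\,T(X,X)\big],\\
e^{\kappa v}\Div(e^{-\kappa v}b\,\Phi X)&=3bw\delta+\frac bw(\sigma-s\tau+2s\delta)-b's\delta-\kappa\big[b\tr\Phi-wb'\,\Phi(X,X)\big].
\end{align*}
The function $a$ satisfies
\begin{equation}\label{ode}
wa-sa'=1,\qquad\text{and hence}\qquad a+3wa'-sa''=0 .
\end{equation}
We add the two divergences. The terms containing $\sigma$ cancel, because $b=wa'$. The coefficient of $\tau$ is $wa-sa'=1$. The coefficient of $\delta$ is
\[
3w^2a'+sa'-swa''=sa'-wa=-1 .
\]
The sum is therefore
\begin{equation}\label{identity}
\tau-\delta-\kappa\big[a\tr T-b\,T(X,X)\big]+\kappa\big[-b\tr\Phi+wb'\,\Phi(X,X)\big].
\end{equation}

It remains to estimate the two brackets. We have $wb'=b+w^2a''\ge b$, $b\le0$ and $\Phi>0$. Thus the second bracket is at least $-b\,(\tr\Phi-\Phi(X,X))\ge0$. Since $T\ge0$, the first bracket is at most $(a-sb)\tr T$. By \eqref{ode},
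\[
a-sb=sa+w=\vartheta\sin\vartheta+\cos\vartheta\le\frac\pi2\qquad\text{for }0\le\vartheta\le\frac\pi2 .
\]
The proposition follows.
\end{proof}

\section{A priori estimates and the Dirichlet problem}\label{sec:pde}

We prove Theorem~\ref{thm:dirichlet} by the method of continuity. Replacing $(g,v,f)$ by $(\kappa^2g,\kappa v,\kappa^{-3}f)$, we may assume that $\kappa=1$. For $0\le t\le1$, consider the problem
\begin{equation}\label{family}
\det B=f_t:=1+t(f-1)\ \text{ in }D,\qquad v=0\ \text{ on }\p D .
\end{equation}
In Lemmas~\ref{lem:gradient}--\ref{lem:C2}, $v$ is a smooth admissible solution of \eqref{family} for some $t\in(0,1]$. The positive constants $c,C$ and the $O(\cdot)$ terms depend only on $D$, $g$ and $f$. None of them enters \eqref{key}.

\subsection{The gradient estimate}
The equation degenerates at $|\nabla v|=1$, so we need a positive lower bound for $w$. This is where the curvature hypothesis is used.

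\begin{lemma}\label{lem:gradient}
There are constants $\mu\in(0,1)$ and $c>0$, independent of $t$ and $v$, such that $-\mu d\le v\le0$ and $w\ge c$ in $D$.
\end{lemma}

\begin{proof}
At an interior maximum of $v$ we would have $0<B\le g$, contradicting $f_t>1$. Hence $v\le0$.

Choose $\ell_0\ge0$ with $\II\ge-(\tanh\ell_0)g$, and put $\lambda=\tanh(\ell_0+r_D)<1$. Fix $\e\in(0,1)$ with $(1-\lambda)^2/\e>\max f$, and let $\mu=\sqrt{1-\e^2}$. Suppose that $v+\mu d$ has a negative minimum. It is attained at an interior point $x$. The smooth function
\[
\psi=d(x)+\frac{v(x)-v}{\mu}
\]
then satisfies $\psi\le d$, with equality at $x$.

Let $\gamma:[0,\ell]\to D$ be a shortest unit speed geodesic from $\p D$ to $x$, and let $e=\gamma'(\ell)$. Given $Y\in T_xM$, extend $Y^\perp=Y-\langle Y,e\rangle e$ along $\gamma$ by parallel transport. Vary $\gamma$ through curves joining $\p D$ to $\exp_x(hY)$, with variation field
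\[
j(\rho)Y^\perp+\frac\rho\ell\langle Y,e\rangle\gamma'(\rho),\qquad j(\rho)=\frac{\cosh(\rho+\ell_0)}{\cosh(\ell+\ell_0)} .
\]
The lengths $L(h)$ of these curves satisfy $L(0)=\ell$ and $L'(0)=\langle Y,e\rangle$. By the second variation formula and $\sec\ge-1$,
\[
L''(0)\le\Big(\int_0^\ell(j'^2+j^2)\,d\rho+j(0)^2\tanh\ell_0\Big)|Y^\perp|^2=\tanh(\ell+\ell_0)\,|Y^\perp|^2 .
\]
Since $\psi(\exp_x(hY))\le L(h)$ with equality at $h=0$, we find that $\nabla\psi=e$ and $\nabla^2\psi\le\lambda(g-e\otimes e)$ at $x$. Consequently $X=-\mu e$ and $w=\e$ at $x$, and
\[
wB=-\mu\nabla^2\psi+g-\mu^2e\otimes e\ge(1-\lambda)(g-e\otimes e)+\e^2e\otimes e .
\]
This gives $\det B(x)\ge(1-\lambda)^2/\e>\max f$, a contradiction. Thus $v\ge-\mu d$.

It follows that $0\le\p_\nu v\le\mu$ and $w\ge\e$ on $\p D$. By \eqref{first}, we have $\nabla(e^{-v}w)=-e^{-v}BX$. At an interior minimum of $e^{-v}w$ we therefore have $X=0$, and so $e^{-v}w\ge1$ there. Hence $e^{-v}w\ge\e$ in $D$, which gives $w\ge\e e^{-r_D}$.
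\end{proof}

\subsection{Second derivative estimates}
These estimates follow the classical scheme of Pogorelov and of Caffarelli, Nirenberg and Spruck \cite{CNS}, with a boundary barrier of the type used by Guan \cite{Gu}. It is convenient to change the unknown. Let
\[
u=-e^{-v},\qquad U=\nabla^2u-ug=e^{-v}wB,\qquad q=u^2-|\nabla u|^2=e^{-2v}w^2 .
\]
By Lemma~\ref{lem:gradient}, we have $-C\le u\le-1$, $|\nabla u|\le C$ and $c\le q\le C$. The equation becomes
\begin{equation}\label{equ}
\log\det U=\log f_t+\tfrac32\log q,\qquad\text{and}\qquad\nabla q=-2U\nabla u .
\end{equation}
Let $(U^{ij})$ be the inverse of $U$, and set
\[
\calT=\tr U^{-1},\qquad \calL h=U^{ij}h_{ij}+3q^{-1}\langle\nabla u,\nabla h\rangle .
\]
Subscripts denote covariant derivatives. The Ricci identities give
\begin{equation}\label{commute}
U_{ij,l}=U_{il,j}+O(1),\qquad U_{ij,lm}=U_{lm,ij}+O(1+|U|).
\end{equation}
Differentiating \eqref{equ} once, we obtain
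\begin{equation}\label{once}
U^{ij}U_{ij,l}=(\log f_t)_l-3q^{-1}U_{lm}u_m .
\end{equation}
Let $Z$ be a fixed smooth vector field on $D$. From \eqref{equ}--\eqref{once} and $U^{ij}u_{jl}=\delta_{il}+uU^{il}$, we find
\begin{equation}\label{L}
\calL u\le C-\calT,\qquad \calL q=-2\tr U+O(1+\calT),\qquad \calL\langle Z,\nabla u\rangle=O(1+\calT).
\end{equation}
In the last two formulas, the first order part of $\calL$ cancels the contribution of the last term of \eqref{once}. The last bound also depends on $Z$.

\begin{lemma}\label{lem:boundary}
We have $|U|\le C$ on $\p D$.
\end{lemma}

\begin{proof}
On $\p D$ we have $u=-1$ and $0\le\p_\nu u\le\mu$. The restriction of $U$ to $T\p D$ is $g+(\p_\nu u)\II$, which lies between $cg$ and $Cg$.

To bound the mixed entries we construct a barrier. The function $\underline u=-e^{\mu d}$ is smooth near $\p D$, and $-Cd\le\underline u-u\le0$ by Lemma~\ref{lem:gradient}. On $\p D$, the tensor $\nabla^2\underline u-\underline ug$ is block diagonal with blocks $g+\mu\II$ and $1-\mu^2$. Hence it is at least $4c_0g$ in a fixed collar of $\p D$, for some $c_0>0$. For small $\eta>0$ and $N\ge1$, consider
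\[
\Theta=\underline u-u-\eta d+\tfrac N2d^2\qquad\text{on }\{d\le\eta/N\}.
\]
On this set $|Nd-\eta|\le\eta$ and $|\underline u-u|\le C\eta$. Therefore
\[
\calL\Theta\ge(4c_0-C\eta)\calT+NU^{ij}d_id_j-C,
\]
with $C$ independent of $\eta$ and $N$. Fix $\eta$ so that $C\eta\le2c_0$. By the arithmetic-geometric mean inequality,
\[
c_0\calT+NU^{ij}d_id_j\ge3\big(c_0^2N/\det U\big)^{1/3}\ge cN^{1/3}.
\]
We can thus fix $N$ so large that $\calL\Theta\ge c_0(1+\calT)$. Moreover, $\Theta=0$ on $\p D$ and $\Theta\le-\eta^2/(2N)$ on $\{d=\eta/N\}$.

Let $Z$ be tangent to $\p D$. Then $h=\langle Z,\nabla u\rangle$ is bounded and vanishes on $\p D$. By \eqref{L} and the maximum principle, $|h|\le-C\Theta\le Cd$ in the collar. Differentiating in the normal direction gives $|U(Z,\nu)|\le C$ on $\p D$. Finitely many such fields span $T\p D$, so the mixed entries of $U$ are bounded. Finally,
\[
\det U=U(\nu,\nu)\det(U|_{T\p D})+O(1)\qquad\text{on }\p D,
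\]
and this bounds $U(\nu,\nu)$.
\end{proof}

\begin{lemma}\label{lem:C2}
We have $cg\le U\le Cg$ in $D$.
\end{lemma}

\begin{proof}
Since $\det U\ge c$, it suffices to prove the upper bound. We maximize
\[
W=\log U(\xi,\xi)-\alpha q-\beta u
\]
over the unit tangent bundle of $D$, where $\alpha$ and $\beta$ are constants to be chosen. By Lemma~\ref{lem:boundary}, we may assume that the maximum is attained over an interior point $x$. Choose an orthonormal basis at $x$ in which $U$ is diagonal and $\xi=e_1$, and extend it by radial parallel transport. We may assume that $U_{11}\ge1$.

Differentiating \eqref{once} in the direction $e_1$ and using \eqref{commute}, we get at $x$
\[
\calL U_{11}\ge\sum_{i,j}U^{ii}U^{jj}U_{ij,1}^2-CU_{11}^2-CU_{11}\calT .
\]
For $i\ne1$, \eqref{commute} gives $U_{11,i}^2\le2U_{1i,1}^2+C$. Hence
\[
\frac1{U_{11}}\sum_iU^{ii}U_{11,i}^2\le\sum_{i,j}U^{ii}U^{jj}U_{ij,1}^2+C\calT ,
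\]
and so $\calL\log U_{11}\ge-CU_{11}-C\calT$ at $x$. Together with \eqref{L}, this yields
\[
0\ge\calL W\ge(2\alpha-C)U_{11}+(\beta-C-C\alpha)\calT-C(\alpha+\beta).
\]
Choosing first $\alpha$ and then $\beta$ large, we obtain $U_{11}(x)\le C$. Thus $W\le C$ everywhere, and the lemma follows.
\end{proof}

\subsection{Existence and the estimate on domains}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Let $I$ be the set of $t\in[0,1]$ for which \eqref{family} has a smooth admissible solution. The function $v=0$ shows that $0\in I$. At an admissible function, the linearization of $v\mapsto\log\det B$ is elliptic and has no zeroth order term. Hence $I$ is open, by the implicit function theorem and Schauder theory.

By Lemmas~\ref{lem:gradient} and~\ref{lem:C2}, the solutions are bounded in $C^2(D)$, with $q\ge c$ and $U\ge cg$. Along these solutions, \eqref{equ} is uniformly elliptic and concave in the second derivatives. The Evans--Krylov estimates up to the boundary \cite[Sections 17.4 and 17.8]{GT}, applied in local coordinates, give a uniform $C^{2,\alpha}(D)$ bound. Schauder theory then bounds all higher derivatives. Limits of solutions are admissible, so $I$ is closed. Therefore $1\in I$. The inequalities $-d\le v\le0$ are contained in Lemma~\ref{lem:gradient}.
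\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Since $T>0$, the function $k$ is smooth and positive, so Theorem~\ref{thm:dirichlet} applies. The arithmetic-geometric mean inequality gives
\[
T:B\ge3(\det T\det B)^{1/3}\ge3k .
\]
Because $v\le0$ in $D$ and $v=0$ on $\p D$, we have $X=(\sin\vartheta)\nu$ on $\p D$, where $w=\cos\vartheta$. The normal component of the vector field in Proposition~\ref{prop:div} is therefore
\[
\vartheta\,T(\nu,\nu)+b(w)\sin\vartheta\,(\cof B)(\nu,\nu)\le\frac\pi2T(\nu,\nu).
\]
The divergence theorem and $\det B=k+\kappa^3$ now give
\[
\int_De^{-\kappa v}\big[2k+(T:B-3k)\big]\le\frac\pi2\int_{\p D}T(\nu,\nu)+\kappa\int_De^{-\kappa v}\Big(\frac\pi2\tr T+\kappa^2\Big).
\]
All the integrands are nonnegative, and $1\le e^{-\kappa v}\le e^{\kappa r_D}$. This proves \eqref{key}.
\end{proof}

\section{Proofs of the global inequality and the local bound}\label{sec:main}

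To apply Theorem~\ref{thm:domain} we need smooth domains that are almost convex. They will be sublevel sets of smoothed Busemann functions or distance functions. The smoothing is the Riemannian convolution of Greene and Wu.

\begin{lemma}[{\cite[Section 2]{GW}}]\label{lem:GW}
Let $\varphi_0$ be a $1$-Lipschitz function on an open subset of $M$, and let $\Lambda\ge0$. Assume that $\varphi_0(\gamma(t))+\Lambda t^2/2$ is convex for every unit speed geodesic $\gamma$ in this set. For every compact subset $Q$ and every $\e\in(0,1)$, there is a smooth function $\varphi$ near $Q$ with
\[
|\varphi-\varphi_0|\le\e,\qquad|\nabla\varphi|\le2,\qquad\nabla^2\varphi\ge-(\Lambda+\e)g\qquad\text{on }Q .
\]
\end{lemma}

\subsection{The global inequality}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:global}]
We may assume that $G>0$ at some point, since otherwise the integral vanishes. By the soul theorem \cite{CG} and Perelman's solution of the soul conjecture \cite{Per}, $M$ is then diffeomorphic to $\R^3$. By \cite{CG}, there is a $1$-Lipschitz convex function $\varphi_0$ on $M$ with compact sublevel sets. We normalize it so that $\min\varphi_0=\varphi_0(o)=0$.

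Fix $L\ge3$ and let $Q=\{\varphi_0\le L+3\}$. Below, $C_L$ denotes constants that depend on $M$ and $L$ but not on $\e$. For small $\e>0$, let $\varphi$ be given by Lemma~\ref{lem:GW} with $\Lambda=0$. Put
\[
D_t=\{x\in Q:\varphi(x)\le t\}\quad\text{for }L\le t\le L+1,\qquad\kappa=3\e\diam Q .
\]
Then $\{\varphi_0\le L-1\}\subset D_t\subset\{\varphi_0\le L+2\}$.

{\it Step 1: $D_t$ is a domain with $\II>-\kappa g$.}
Let $x\in Q$ satisfy $\varphi(x)\ge1$. A shortest geodesic from $x$ to $o$ lies in $Q$ and has length $\ell\le\diam Q$. Along it we find
\[
\e\ge\varphi(o)\ge1-\ell|\nabla\varphi(x)|-\e\ell^2/2 .
\]
Hence $|\nabla\varphi(x)|\ge(2\diam Q)^{-1}$ if $\e$ is small. Thus $\p D_t$ is smooth, and $\II=\nabla^2\varphi/|\nabla\varphi|>-\kappa g$ on $T\p D_t$.

{\it Step 2: $\p D_t$ is connected.}
Each component of $D_t$ contains a critical point of $\varphi$. By Step 1, that point lies in $\{\varphi_0\le2\}$, which is a connected subset of $D_t$. So $D_t$ is connected.

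Suppose that $M\setminus D_t$ has a bounded component $\Omega$. The maximum principle for the convex function $\varphi_0$ gives $\varphi_0\le t+\e$ on $\Omega$, so that $\overline\Omega\subset Q$. Then $\varphi$ has a local maximum in $\Omega$ with value greater than $t$, contrary to Step 1. Since $M\cong\R^3$, it follows that $M\setminus D_t$ is connected. The Mayer--Vietoris sequence now shows that $\p D_t$ is connected. In particular, its Euler characteristic is at most $2$.

{\it Step 3: choice of $t$.}
Let $H=\tr\II$. We have $|\nabla\varphi|H\le\Delta\varphi+3\e$ on $\p D_t$, and $\Delta\varphi+3\e\ge0$ on $Q$. Fix a cutoff function $\zeta\ge0$ that is supported in the interior of $Q$ and equals $1$ on $\{\varphi_0\le L+2\}$. By the coarea formula and an integration by parts,
\[
\int_L^{L+1}\!\!\int_{\p D_t}(H+2\kappa+1)\,dt\le\int_Q\zeta\,(\Delta\varphi+3\e+4\kappa+2)\le C_L .
\]
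Since $H+2\kappa>0$, we can choose $t$ so that $D=D_t$ satisfies $|\p D|+\int_{\p D}|H|\le C_L$.

{\it Step 4: the boundary term.}
The Gauss curvature of $\p D$ is $G(\nu,\nu)+\det\II$. The Gauss--Bonnet theorem and Steps 2 and 3 give
\[
\int_{\p D}T(\nu,\nu)\le4\pi-\int_{\p D}\det(\II+\kappa g)+C_L\kappa .
\]
Since $\sec\ge0$, the comparison theorem of Heintze and Karcher \cite{HK} bounds the Jacobian of the outer normal exponential map at distance $\rho$, up to the first focal point, by $\det(g+\rho\II)\le\det(g+\rho(\II+\kappa g))$. These determinants are taken on $T\p D$. As $o\in D$, we obtain
\[
\vol B_R(o)\le\frac{R^3}3\int_{\p D}\det(\II+\kappa g)+O(R^2)\qquad\text{as }R\to\infty .
\]
Hence $\int_{\p D}\det(\II+\kappa g)\ge4\pi\theta$.

Theorem~\ref{thm:domain} now yields
\begin{equation}\label{final}
2\int_Dk+\int_D(T:B-3k)\le2\pi^2(1-\theta)+C_L\kappa .
\end{equation}
Here $k\ge\sqrt{\det G}$, $T:B\ge3k$ and $D\supset\{\varphi_0\le L-1\}$. We let $\e\to0$ and then $L\to\infty$ to conclude.
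\end{proof}

\subsection{The case of equality}

\begin{proof}[End of the proof of Theorem~\ref{thm:global}]
For a complete convex hypersurface with $\sec>0$, the Gauss map is injective and its Jacobian is $\sqrt{\det G}$. If the image is an open hemisphere, the integral is therefore $\pi^2$.

Conversely, assume that $\sec>0$ and $\int_M\sqrt{\det G}=\pi^2$. Define
\[
S=\sqrt{\det G}\;G^{-1},\qquad\text{so that}\qquad S>0,\quad\cof S=G .
\]
Thus $S$ satisfies the Gauss equation. We show that it also satisfies the Codazzi equation.

In \eqref{final}, take $L=j\to\infty$, and choose $\e_j$ so small that $\kappa_j\to0$ and $C_j\kappa_j\to0$. We label the corresponding objects by $j$. Every compact set lies in $D_j$ for large $j$, and \eqref{final} gives
\[
\int_{D_j}(T_j:B_j-3k_j)\to0 .
\]
Let $S_j=k_jT_j^{-1}$, and let $y_1,y_2,y_3>0$ be the eigenvalues of $S_j^{-1}B_j$. Their sum is $T_j:B_j/k_j$, and their product is $\det B_j/k_j\ge1$. Hence
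\[
\sum_i(y_i-1-\log y_i)\le k_j^{-1}(T_j:B_j-3k_j)\to0\qquad\text{in }L^1_{loc}(M).
\]
For each $\eta>0$ there is $C_\eta$ such that $|y-1|\le\eta+C_\eta(y-1-\log y)$ for all $y>0$. Since $S_j\to S$ locally uniformly, we deduce that $B_j\to S$ in $L^1_{loc}(M)$.

The pairs $(X_j,w_j)$ have unit length, and they are bounded in $W^{1,1}_{loc}$ by \eqref{first}. A subsequence converges almost everywhere to a pair $(X,w)$ with $w\ge0$ and $|X|^2+w^2=1$. Passing to the limit in \eqref{first}, we obtain
\[
\nabla X=wS,\qquad\nabla w=-SX
\]
in the sense of distributions. These equations imply that $X$ and $w$ are smooth. At a zero of $w$ we would have $\nabla w=0$ and $|X|=1$, which is impossible because $S>0$. So $w>0$ everywhere.

Since $\nabla X$ is symmetric and $M\cong\R^3$, we can write $X=\nabla v$. For this function $v$ and $\kappa=0$, we have $B=S$ and $E=0$. By \eqref{codazzi}, $S$ satisfies the Codazzi equation.

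The fundamental theorem of hypersurface theory now provides an isometric immersion $M\to\R^4$ with second fundamental form $S>0$. By Sacksteder's theorem \cite{Sa}, it is an embedding onto the boundary of a closed convex set. This set is unbounded, so it contains a ray. The Gauss image is open, and it therefore lies in an open hemisphere. It has volume $\pi^2$, so it is dense in that hemisphere. The outer normals of a closed convex set fill the interior of the convex cone that they generate. Hence the Gauss image is the whole open hemisphere.
\end{proof}

\subsection{The local bound}
Here $\kappa$ is a large absolute constant, and the Gauss--Bonnet theorem is replaced by Petrunin's estimate.

\begin{theorem}[\cite{Pet}]\label{thm:petrunin}
There is an absolute constant $C$ such that $\int_{B_1(p)}\scal\le C$ for every complete three-manifold with $\sec\ge-1$ and every point $p$ in it.
\end{theorem}

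The next lemma is a variant of Gromov's packing argument for critical points of distance functions \cite{Gr}.

\begin{lemma}\label{lem:scale}
There is an absolute constant $r_0>0$ with the following property. Assume $\sec\ge-1$ and $M\ne B_1(p)$. Then there are $r\in[r_0,\frac1{100}]$ and a smooth function $\varphi$ near $\overline{B_r(p)}$ such that
\[
|\nabla\varphi|\le2,\qquad\nabla^2\varphi\ge-\frac{g}{20r},\qquad\varphi\le\dist(p,\cdot)+\frac r{100}\qquad\text{on }\overline{B_r(p)},
\]
and $\varphi>r/3$ on $\p B_r(p)$.
\end{lemma}

\begin{proof}
For $j\ge0$, let $R_j=100^{-j}$ and $d_j=\dist(\cdot,M\setminus B_{R_j}(p))$. Call $j$ {\it bad} if there is a point $x_j$ with
\[
\dist(p,x_j)=R_{j+1}\qquad\text{and}\qquad d_j(x_j)>R_j-\tfrac12R_{j+1}.
\]
For each bad $j$, fix a shortest unit speed geodesic $\gamma_j$ from $p$ to $x_j$.

Let $i<j$ be bad. The length of $\gamma_i$ is at least $R_j$, and $\gamma_i(R_j)\notin B_{R_j}(p)$. Therefore
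\[
\dist\big(x_j,\gamma_i(R_{j+1})\big)\ge d_j(x_j)-(R_j-R_{j+1})>\tfrac12R_{j+1}.
\]
If $\omega$ is the angle between $\gamma_i$ and $\gamma_j$ at $p$, Toponogov's theorem bounds the left hand side by $\omega\sinh R_{j+1}\le2\omega R_{j+1}$. Thus $\omega>1/4$. The number of bad indices is consequently at most an absolute constant $N_0$.

Choose $j\le N_0$ that is not bad, and put $r=R_{j+1}$ and $\varphi_0=R_j-d_j$. Then $\varphi_0$ is $1$-Lipschitz, $\varphi_0(p)=0$, and $\varphi_0\ge r/2$ on $\p B_r(p)$. On $B_{2r}(p)$ we have $d_j\ge98r$. By the Hessian comparison theorem, $\varphi_0$ satisfies the hypothesis of Lemma~\ref{lem:GW} on this ball with $\Lambda=\coth(98r)<1/(40r)$. That lemma, with $\e$ small, gives $\varphi$. We may take $r_0=100^{-N_0-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
In this proof $C$ denotes absolute constants. Assume first that $\diam M\ge2$, so that Lemma~\ref{lem:scale} applies at every point $p$. Take $r$ and $\varphi$ from that lemma, and put
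\[
\kappa=\frac1r,\qquad D_t=\{x\in B_r(p):\varphi(x)\le t\}\quad\text{for }\frac r4\le t\le\frac r3 .
\]
These sets are compact and contain $B_{r/5}(p)$. For $x\in\p D_t$, following a shortest geodesic from $x$ to $p$ gives
\[
\frac r{100}\ge\varphi(p)\ge\frac r4-r|\nabla\varphi(x)|-\frac r{40}.
\]
Hence $|\nabla\varphi(x)|>1/5$. Thus $D_t$ is a domain with $\II\ge-g/(4r)>-\kappa g$.

We have $100\le\kappa\le1/r_0$, so $T\ge G+g\ge0$ and $T>0$. Theorem~\ref{thm:petrunin} and the Bishop volume comparison give
\[
\int_{B_r(p)}\tr T\le\int_{B_1(p)}\big(\tfrac12\scal+3\kappa^2\big)\le C .
\]
By the coarea formula, there is $t\in[r/4,r/3]$ with
\[
\int_{\p D_t}T(\nu,\nu)\le\frac{24}r\int_{B_r(p)}\tr T\le C .
\]
Applying Theorem~\ref{thm:domain} to this domain, for which $\kappa r_{D_t}\le2$, we obtain
\[
\int_{B_{r_0/5}(p)}\sqrt{\det(G+g)}\le\int_{D_t}\sqrt{\det T}\le C .
\]
By the Bishop--Gromov inequality, a closed ball of radius $2$ is covered by at most $C$ balls of radius $r_0/5$. The integral of $\sqrt{\det(G+g)}$ over such a ball is therefore at most $C$.

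If $\diam M<2$, choose $\lambda>1$ so that $\tilde g=\lambda^2g$ has diameter $2$. This metric has $\sec\ge-1$, and
\[
\prod_i(K_i+1)^{1/2}\,dV_g=\prod_i(\tilde K_i+\lambda^{-2})^{1/2}\,dV_{\tilde g}\le\prod_i(\tilde K_i+1)^{1/2}\,dV_{\tilde g}.
\]
The first case bounds the integral of the right hand side over all of $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The integral is scale invariant. For the first assertion, we rescale so that $\diam M<1$ and apply Theorem~\ref{thm:local}.

For the second, the two-sphere divides $M$ into two domains with $\II=0$. For each of them, $\int_{\p D}G(\nu,\nu)=4\pi$ by the Gauss--Bonnet theorem. Letting $\kappa\to0$ in \eqref{key}, we find that each domain contributes at most $\pi^2$.
\end{proof}

\end{document}
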